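\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
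\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\PGL}{\operatorname{PGL}}

\begin{document}

\title[Endomorphisms of Fano varieties]{Endomorphisms of Fano varieties in arbitrary dimension and characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study endomorphisms whose degree is invertible in the ground field. In every dimension and characteristic, a smooth Fano variety has an int-amplified endomorphism of this kind if and only if it is toric. If it is simply connected and has no global $1$-forms, then it has a non-isomorphic one if and only if it has a toric direct factor. This last statement fails for arbitrary smooth Fano varieties. We also prove that a smooth projective separably rationally connected variety with a polarized endomorphism of invertible degree is toric.
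\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field $k$ is algebraically closed, of arbitrary characteristic $p\ge0$. Endomorphisms are assumed surjective. We say that an endomorphism has \emph{invertible degree} if its degree is nonzero in $k$. This excludes Frobenius but allows wild ramification.

Toric varieties carry power maps, and one expects them to account for the endomorphisms of rationally connected varieties. An endomorphism $f$ is \emph{polarized} if $f^*H\sim qH$ with $H$ ample and $q>1$. It is \emph{int-amplified} if $f^*H-H$ is ample for some ample $H$. The following question was asked in characteristic zero in \cite[Question 4.4]{Fak} and \cite[Question 1.1]{MZZ}.

\begin{question}\label{que}
Must a smooth projective separably rationally connected variety be toric if it has a polarized, or int-amplified, endomorphism of invertible degree?
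\end{question}

In characteristic zero, Nakayama \cite{Nak02} settled the case of surfaces. Building on \cite{ARV,HM}, Meng, Zhang and Zhong \cite{MZZ} proved that the smooth Fano threefolds with a non-isomorphic endomorphism are the toric ones and the products of $\PP^1$ with a del Pezzo surface. Later work treats Fano fourfolds with a conic bundle \cite{JZ}, threefolds of Picard number two \cite{CMZ}, and Galois endomorphisms \cite{JL}.

In positive characteristic, the case of surfaces is again due to Nakayama \cite{Nak10}. Kawakami and Totaro \cite{KT} showed that an int-amplified endomorphism of invertible degree forces Bott vanishing. They used this to treat hypersurfaces and, in Picard number one, Fano threefolds and Fano fourfolds of index at least two. Totaro \cite{Tot} then treated int-amplified endomorphisms of all Fano threefolds, using their classification.

We remove the restrictions on dimension and characteristic together. Consider the condition
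\begin{equation}\tag{S}
\pi_1^{\text{\'et}}(X)=1\quad\text{and}\quad H^0(X,\Omega^1_X)=0 .
\end{equation}
It holds for smooth projective separably rationally connected varieties (cf.~\cite{Deb}), hence for smooth Fano varieties in characteristic zero. It also holds for smooth Fano threefolds in every characteristic (Lemma \ref{lem-fanoS}).

\begin{mainthm}
Let $X$ be a smooth Fano variety satisfying (S). Then $X$ has a non-isomorphic endomorphism of invertible degree if and only if $X\cong T\times Y$ with $T$ toric of positive dimension. For any such endomorphism, the decomposition can be chosen so that an iterate is $f_T\times f_Y$, with $f_Y$ an automorphism of $Y$.
\end{mainthm}

For int-amplified endomorphisms, condition (S) is not needed.

\begin{theorem}\label{thm-fano}
For a smooth Fano variety $X$, the following are equivalent.
\begin{enumerate}
\item $X$ is toric.
\item $X$ has a polarized endomorphism of invertible degree.
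\item $X$ has an int-amplified endomorphism of invertible degree.
\end{enumerate}
\end{theorem}

For polarized endomorphisms, the Fano condition is not needed. This answers the polarized case of Question \ref{que}.

\begin{theorem}\label{thm-pol}
A smooth projective variety satisfying {\rm(S)} is toric if and only if it has a polarized endomorphism of invertible degree.
\end{theorem}

\begin{corollary}\label{cor}
Let $X$ be a smooth Fano variety with a non-isomorphic endomorphism of invertible degree.
\begin{enumerate}
\item If $X$ has Picard number one, then it is a projective space.
\item If $\dim X=3$, then $X$ is toric or the product of $\PP^1$ with a del Pezzo surface.
\end{enumerate}
\end{corollary}

\begin{remark}[\textbf{The hypotheses}]
Condition (S) cannot be dropped from the Main Theorem; see Example \ref{ex}. In Theorem \ref{thm-pol}, ``of invertible degree'' cannot be weakened to ``separable'' \cite[Example 4.5]{Nak10}. For $p>0$, Theorem \ref{thm-str} also answers the int-amplified case of Question \ref{que} when the nef cone is rational polyhedral. We do not settle that case for an arbitrary nef cone.
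\end{remark}

The proof takes place in positive characteristic, and characteristic zero follows by reduction. It has four steps.
\begin{itemize}
\item[(\textbf{A})] Suitable minimal rational curves are the lines in the fibres of an $f$-equivariant $\PP^r$-bundle, defined on an open subset of $X$ (Sections \ref{sec-curves} and \ref{sec-fib}).
\item[(\textbf{B})] The induced map of generic fibres has good reduction along every vertical divisor (Section \ref{sec-val}).
\item[(\textbf{C})] A torus of dimension $r$ acts on $X$ along the fibres (Section \ref{sec-split}).
\item[(\textbf{D})] A component of its fixed locus is a smooth projective model of the base and inherits an endomorphism, so induction applies (Section \ref{sec-str}).
\end{itemize}

Several ideas come from earlier work. The splitting of differential forms by the trace is the key tool of \cite{KT}, which extends an argument of Fujino for toric varieties. Step A combines it with Mori's method \cite{Mor}, Tango's description of the kernel of Frobenius on $H^1$ \cite{Tango}, and quotients by foliations as in Shen \cite{Shen}. Webs of subvarieties with trivial normal bundle were applied to endomorphisms in \cite{HM,HN}. Step B is an analogue for valuations of the linearity of totally invariant subvarieties of complex projective space, proved with differential forms by Luo--Meng \cite{LM} and Matsuzawa--Yoshikawa \cite{MY}. The use of invariant theory in Step C follows Amerik and Amerik--Kuznetsova \cite{Ame,AK}.

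\section{Preliminaries}

\begin{notation}\label{not}
Until the end of Section \ref{sec-str}, we assume that $p>0$ and that $k$ is uncountable.
\begin{itemize}
\item $X$ is a smooth projective variety of dimension $n$, and $f$ is an endomorphism of invertible degree. Thus $f$ is finite, flat and separable. We write $\Fr$ for the absolute Frobenius.

\item A finite surjection $g\colon V'\to V$ of smooth varieties has a trace $g_*\Omega^j_{V'}\to\Omega^j_V$. It commutes with $d$, and its composition with $g^*$ is multiplication by $\deg g$ (Garel, Kunz; see \cite[Tag 0FLC]{St}). Hence $\Omega^1_X$ is a direct summand of $f^m_*\Omega^1_X$ for every $m$.

\item We say that $(X,f)$ satisfies (E) if some ample Cartier divisor $H$ is a finite sum
\begin{equation}\tag{E}
H\equiv\sum_{\lambda\ge1}H_\lambda,\qquad H_\lambda\text{ a nef real class},\qquad f^*H_\lambda\equiv\lambda H_\lambda .
\end{equation}
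This holds if $f$ is polarized. It holds after iteration if the nef cone is rational polyhedral, since an iterate multiplies each extremal ray by a positive integer. By the cone theorem, this includes Fano varieties.

\item The \emph{image} of a valuation $v$ of $k(X)$ is $v\circ f^*$. We call $v$ \emph{totally periodic} if, for some $m>0$, we have $v\circ f^{m*}=\lambda v$ and $v$ is the only preimage of $\lambda v$ under $f^m$. If moreover $v$ is divisorial and $\lambda>1$, we call $v$ \emph{attracting}. A set of valuations which is finite up to scaling and stable under preimages consists of totally periodic valuations. We identify prime divisors with their valuations.
\end{itemize}
\end{notation}

\begin{lemma}\label{lem-S}
Assume {\rm(S)}.
\begin{enumerate}
\item Let $G$ be a finite group scheme over $k$. A $G$-torsor over $k(X)$ which extends over the local ring of every prime divisor is trivial.
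\item Every numerically trivial line bundle on $X$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By d\'evissage along normal subgroups, we may assume that $G$ is \'etale or of height one. The \'etale case follows from purity. In height one, the Frobenius pullback of the torsor has a canonical section. The derivative of this section for the canonical connection is a $1$-form with values in $\operatorname{Lie}G^{(p)}$. It is regular in codimension one, hence zero. So the section descends.

(2) There is no prime-to-$p$ torsion in $\Pic X$, because $X$ is simply connected. There is no $p$-torsion, because $(\Pic X)[p]$ is the group of global closed $1$-forms fixed by the Cartier operator \cite[III.4.14]{Mil}. Hence the proper group $\Pic^\tau X$ has only one $k$-point.
\end{proof}

\begin{lemma}\label{lem-fanoS}
A smooth Fano variety $X$ satisfies {\rm(S)} if it is a threefold, or if it has an int-amplified endomorphism of invertible degree.
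\end{lemma}

\begin{proof}
In both cases, $H^i(X,\OO_X)=0$ for $i>0$ and $\Pic X$ is torsion free. For threefolds this is \cite[Theorem 2.4]{Tan}. In the other case, Bott vanishing \cite[Theorem C]{KT} kills the higher cohomology of every numerically trivial line bundle $N$, so $h^0(N)=\chi(\OO_X)=1$.

The fundamental group is finite, since $X$ is rationally chain connected \cite{CL}. The universal cover satisfies the same hypothesis as $X$, so it also has $\chi(\OO)=1$. Hence it equals $X$.

The sheaf $\Fr_*\OO_X/\OO_X$ has no cohomology. So the Cartier operator maps the global closed $1$-forms bijectively onto $H^0(\Omega^1_X)$. Therefore all global $1$-forms are closed, and they are spanned by Cartier-fixed forms. These vanish because $(\Pic X)[p]=0$.
\end{proof}

\section{Minimal rational curves}\label{sec-curves}

In Sections \ref{sec-curves}--\ref{sec-split} we assume (S), (E) and $\deg f>1$.

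A \emph{$q$-curve} is a nonconstant map $\PP^1\to X$ on which $H_\lambda$ has degree zero for all $\lambda\ne q$. A point $x\in X$ is \emph{regular} if, for every $m$, the map $f^m$ is \'etale at some point over $x$. Very general points are regular. A \emph{leaf} is an unramified morphism $\PP^r\to X$ with trivial normal bundle.

\begin{theorem}\label{thm-leaf}
For some $q>1$, the $q$-curves cover a dense subset of $X$, and those through a regular point are free.

Let $d$ be the least $H$-degree of a free $q$-curve, and let $r+1$ be the anticanonical degree of one free $q$-curve of degree $d$. Call a free $q$-curve \emph{minimal} if it has these two degrees. Then the space $M$ of pointed minimal curves is smooth and projective over an open set $X^\circ\subseteq X$ containing all regular points. Over $X^\circ$, each connected component of a fibre is the family of lines through a point of an $r$-dimensional leaf.
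\end{theorem}

Fix a multiple $A$ of $H$ and an integer $a>0$ such that $\Omega^1_X$ is a subbundle of a sum of copies of $A$, and the quotient is a subbundle of a sum of copies of $A^a$.

\begin{proof}[Proof of the first assertion]
By (S), the ramification divisor $R_f\sim K_X-f^*K_X$ is nonzero. Expand $H^{n-1}$ into monomials in the $H_\lambda$, and choose a monomial $\gamma$ with $R_f\cdot\gamma>0$. It satisfies $f_*\gamma\equiv q\gamma$ for some $q$, so $H_\lambda\cdot\gamma=0$ for $\lambda\ne q$. As $H\cdot\gamma>0$, we have $q\ge1$. From $R_f\cdot\gamma=(1-q)K_X\cdot\gamma$ we get $q>1$ and $K_X\cdot\gamma<0$.

Approximate $\gamma$ by complete intersection classes, and apply the Miyaoka--Mori theorem \cite[II.5.8]{Kol} to the nef class $H+t(H-H_q)$. Through a very general point we obtain rational curves whose degree for this class is bounded independently of $t$. They lie in finitely many numerical classes, so for large $t$ they are $q$-curves.

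Let $h$ be a $q$-curve through a regular point, and suppose that $\OO(1)\subseteq h^*\Omega^1_X$. Normalize a component of $\PP^1\times_{X,f^m}X$ along which $f^m$ is generically \'etale. We get a curve $C'$, of degree $b$ over $\PP^1$ say, and a nonzero map from a line bundle of degree $b$ to $A|_{C'}$. But $A\cdot C'=bq^{-m}\deg h^*A$, which is less than $b$ for large $m$.
\end{proof}

\begin{notation}
Minimal curves are birational onto their images. They have a smooth moduli space $S$, with universal $\PP^1$-bundle $M\to S$, and the evaluation $M\to X$ is smooth of relative dimension $r-1$ \cite[II.2--3]{Kol}. A limit cycle of minimal curves through a regular point has a free component, so it is itself a minimal curve. Let $X^\circ$ be the complement of the closed set swept out by the other limit cycles. Then $M$ is projective over $X^\circ$.

Let $\pi\colon\cU\to M$ be the universal curve, $\sigma$ its marked section, and $\mu\colon\cU\to X$ the evaluation, which is smooth. Put
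\[
L=\OO(-\sigma)|_\sigma,\qquad \zeta=\sigma+\pi^*L,\qquad \cR=R^1\pi_*\bigl(\mu^*\Omega^1_X(-\sigma)\bigr).
\]
Restrict these to a component of a fibre of $M$ over $X^\circ$, with general member $C$. Since $\mu$ contracts $\sigma$, we have $\mu^*D\equiv(D\cdot C)\zeta$ for every divisor $D$ on $X$. Thus $\zeta$ is nef, and $L$ is ample by bend-and-break and Nakai's criterion.

By duality, $\cR^\vee=\pi_*(\mu^*T_X(-\zeta))$. So $\cR^\vee\otimes L$ is the Atiyah bundle of the $\operatorname{Aut}(\PP^1,0)$-torsor of parametrizations. Dividing by the unipotent radical gives the Atiyah bundle of $L$. Hence the bundle of first jets of $L$ fits into an exact sequence
\begin{equation}\label{eq-jet}
0\to J^1L\to\cR\to\OO\to0 .
\end{equation}

Assume for now that $r\ge2$. Let $\cK$ be the generic fibre over $X$ of a component of $M$, and let $\kappa=H^0(\cK,\OO)$. Let $B$ be a generic complete intersection curve of very ample divisors on $\cK$, taken over an algebraically closed extension field. For a nonzero torsion free sheaf $\cG$ on $\cK_{\bar\kappa}$, put
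\[
\nu(\cG)=\lim_{e\to\infty}\frac{\mu_{\min}(\Fr^{e*}\cG|_B)}{p^e\deg L|_B},
\]
where $\mu_{\min}$ denotes the least slope of a quotient. The sequence is eventually constant \cite[Theorem 2.7]{Lan}. We call $\cG$ \emph{positive} if $\nu(\cG)>0$.
\end{notation}

\begin{proposition}\label{prop-pos}
For every choice of $B$, the bundle $\cR$ on $\cK_{\bar\kappa}$ has no positive subsheaf.
\end{proposition}

For the proof, fix $m$ and form the smooth scheme $\cU'=\cU\times_{X,f^m}X$. It has maps $\pi'\colon\cU'\to M$ and $\mu'\colon\cU'\to X$. Let $\tau$ be the preimage of $\sigma$; it is \'etale over $\cK$. Over $\cK$ we have
\[
\mu'^*A\equiv\varepsilon(\tau+\pi'^*L),\qquad \varepsilon=q^{-m}A\cdot C .
\]
For $j>p^e\varepsilon$, put
\[
N_{e,j}=\mu'^*A^{p^e}(-j\tau),\qquad \cR_{e,j}=R^1\pi'_*N_{e,j}.
\]
The fibres of $\pi'$ over $\cK$ are reduced, and $N_{e,j}$ is negative on all their components. So $\cR_{e,j}$ is a vector bundle on $\cK$, compatible with base change. Frobenius gives $p$-linear maps $\cR_{e,j}\to\cR_{e+1,j'}$ for $j'\le pj$.

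\begin{lemma}\label{lem-tango}
If $p(j-1)<j'\le pj$ and $j'-1>(p^{e+1}+1)\varepsilon$, then the $p$-linear map $\cR_{e,j}\to\cR_{e+1,j'}$ is injective.
\end{lemma}

\begin{proof}
We may replace $M$ by the space of parametrized curves and work at its generic point $h$. Thus $\cU=M\times\PP^1$ and $\sigma=\{t=0\}$. Let $C'$ be the generic fibre of $\pi'$. Cover it by an affine neighbourhood of $\tau$ and by $C'\setminus\tau$.

Let $\eta$ be a cocycle in the kernel, so that $\eta^p=u_1-u_2$ with $u_1$ vanishing to order $j'$ on $\tau$. Using the canonical connection on a $p$-th power, we get
\[
\omega=du_1=du_2\in H^0\bigl(C',\Omega^1_{\cU'/k}\otimes\mu'^*A^{p^{e+1}}\bigr).
\]
Because $h$ is free, $T_{\cU'}|_{C'}$ has a filtration whose successive pieces are the pullbacks of
\[
\ker\bigl(H^0(h^*T_X)\otimes\OO\to h^*T_X\bigr)\cong\OO(-1)^{r+1},\qquad T_{\PP^1},\qquad T_X,
\]
the last one by $\mu'$.

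The first piece kills $t$. On it, $\omega$ therefore gives sections of $\mu'^*A^{p^{e+1}}(\tau)$ vanishing to order $j'$ on $\tau$. These are zero by degree. On the second piece, $\omega$ then gives a section of $\mu'^*A^{p^{e+1}}(-2\tau)$ vanishing to order $j'-1$, which is also zero. On the last piece it gives sections of $\mu'^*A^{p^{e+1}+1}$ vanishing to order $j'-1$, which are zero as well.

Thus $\omega=0$, and $u_i=w_i^p$ since $\cU'$ is smooth over $k$. The order of $w_1$ on $\tau$ is at least $j'/p>j-1$. Hence $\eta=w_1-w_2$ is a coboundary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-pos}]
Suppose that there is a positive subsheaf, and let $\cG$ be the largest one. It is saturated and Galois invariant, and $\Hom(\cG,\cR/\cG)=0$ by maximality. So it is an \'etale point of the Quot scheme and is defined over $\kappa$.

Given any positive $\cG\subseteq\cR$ over $\kappa$, we construct another with $\nu\ge p\,\nu(\cG)$. This is a contradiction, since the slopes of subsheaves of $\cR|_B$ are bounded.

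Choose $e_0$ with $\theta:=p^{-e_0-1}<\nu(\cG)$. Then choose $m$ with $a\varepsilon<1$ and $(p^{e_0+1}+1)\varepsilon<1$. The trace makes $\cR$ a direct summand of $R^1\pi'_*(\mu'^*\Omega^1_X(-\tau))$. This sheaf embeds in a sum of copies of $\cR_{0,1}$, because $\mu'^*A^a(-\tau)$ has no sections on the fibres. So there is a nonzero map $\cG\to\cR_{0,1}$.

Put $j_e=1$ for $e\le e_0$, and $j_e=\theta p^e+1$ for $e>e_0$. Composing with Frobenius, we obtain $p^e$-linear maps
\[
\alpha_e\colon\cG\to\cR_{e,j_e}.
\]
We claim that $\alpha_e=0$ for large $e$. For some $e_1>e_0$, the bundle $\Fr^{e_1*}\cG|_B$ is a quotient of a sum of copies of a line bundle $N$ with $\deg N>\theta p^{e_1}\deg L|_B$. On the Cohen--Macaulay surface $\cU'_B$, consider
\[
Q=\pi'^*N\otimes\mu'^*A^{-p^{e_1}}(\theta p^{e_1}\tau).
\]
It is numerically the pullback of $p^{e_1}(\theta-\varepsilon)\zeta+\pi^*(N-\theta p^{e_1}L)$, so it is ample. For $e=e_1+i$ with $i$ large, Serre duality and Serre vanishing give
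\[
\Hom(N^{p^i},\cR_{e,j_e}|_B)=H^1\bigl(\cU'_B,Q^{-p^i}(-\tau)\bigr)=0 .
\]
This proves the claim.

By Lemma \ref{lem-tango}, the transition maps are injective from $e_0$ onwards. So the first $e$ with $\alpha_e=0$ satisfies $1\le e\le e_0$. By the same lemma, the composite $\cG\to\cR_{e-1,1}\to\cR_{e,2}$ is nonzero. It lands in
\[
\ker(\cR_{e,2}\to\cR_{e,1})=\pi'_*(N_{e,1}|_\tau)\cong L^{\oplus\deg f^m}.
\]
We thus get a nonzero $p^e$-linear map $\cG\to L$. Taking first jets is linear over $p$-th powers, so this lifts to a nonzero linear map $\Fr^{e*}\cG\to J^1L\subseteq\cR$. Its image has $\nu\ge p^e\nu(\cG)$.
\end{proof}

\begin{lemma}\label{lem-sat}
On $\cK_{\bar\kappa}$, the map $H^0(L)\otimes\OO\to J^1L$ is injective with saturated image.
\end{lemma}

\begin{proof}
Let $V\subseteq H^0(L)$ be a minimal subspace for which the corresponding statement fails. Each hyperplane of $V$ spans a saturated trivial subsheaf, which has no further sections. So $V\otimes\OO\to J^1L$ is injective, and it drops rank along a prime divisor $\Delta$. By minimality, the kernels at general points of $\Delta$ span $V$. Take $B$ of high degree, so that the kernels at the points of $B\cap\Delta$ span $V$.

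Let $\cG$ be the saturation of $V\otimes\OO$. It is generically globally generated, and it is not positive. So some $\Fr^{e*}\cG|_B$ has a quotient bundle of degree zero, which must be trivial. This gives a nonzero functional on the Frobenius twist of $V$ that kills all those kernels, a contradiction.
\end{proof}

The next lemma deals with the possible inseparability of $\mu$ on the curves through a fixed point.

\begin{lemma}\label{lem-tower}
The map $H^0(L)\otimes\OO\to J^1L$ is generically surjective.
\end{lemma}

\begin{proof}
Consider pairs of smooth morphisms $S_1\leftarrow M_1\to X_1$ of smooth varieties with the following properties.
\begin{enumerate}
\item[(a)] A general fibre $C$ of $M_1\to S_1$ is $\PP^1$. The bundle $\cD=T_{M_1/X_1}$ satisfies $\cD|_C\cong\OO(-1)^{r-1}$ and $\cD\cap T_{M_1/S_1}=0$.
\item[(b)] The geometric generic fibre of $M_1\to X_1$, with the line bundle $\Omega^1_{M_1/S_1}$, is a Frobenius twist of $(\cK_{\bar\kappa},L)$.
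\item[(c)] For general $x\in X_1$, the $r$-dimensional total space $\cU_x$ of the curves through $x$ maps generically finitely onto its image in $X_1$.
\end{enumerate}
Our component of $M$ gives such a pair after normalizing $X$ in $k(M)$; here (a) follows from freeness and (c) from bend-and-break. Choose a pair for which the degree in (c) is least.

Let $\cF\subseteq T_{M_1}$ be the saturation of $\cD+T_{M_1/S_1}+[\cD,T_{M_1/S_1}]$. By (a), the image of $\cD|_C$ in the tangent space of $S_1$ is spanned by vectors $a_i+tb_i$, where $t$ is a coordinate on $C$. So $\cF$ is the preimage of the subsheaf $\cF_S\subseteq T_{S_1}$ spanned by the $a_i$ and $b_i$.

Evaluating covectors on the tangent directions of the curves gives a map $\Omega^1_{X_1,x}\to H^0(L)$. The annihilator of $\cF$ is the kernel of the induced map $\Omega^1_{X_1,x}\otimes\OO\to J^1L$. This kernel is constant by Lemma \ref{lem-sat}. So $\cF$ is also the preimage of a subsheaf $\cF_X\subseteq T_{X_1}$, which is spanned by the tangent directions. Let $\rho$ be its rank. We must show that $\rho=r$.

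Being pulled back from both sides, $\cF$ is stable under brackets with $\cD$ and $T_{M_1/S_1}$. By the Jacobi identity it is involutive. The $p$-curvature of $\cF_X$ vanishes on the tangent directions, so $\cF$ is $p$-closed.

Remove the loci where the three foliations are not subbundles; this does not affect the general fibres. The quotients form a new pair
\[
S_1/\cF_S\leftarrow M_1/\cF\to X_1/\cF_X .
\]
Its morphisms are base changes of the Frobenius twists of the old ones, so it satisfies (a)--(c). The variety $\cU_x$ maps to its new counterpart by Frobenius, with degree $p^r$.

The images of $\cD$ at two distinct points of $C$ span $\cF_S$. Hence $\cF_X$ is tangent to the image of $\cU_x$, and this image maps to its new counterpart with degree $p^\rho$. The degree in (c) is thus multiplied by $p^{\rho-r}$. Minimality gives $\rho=r$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm-leaf}]
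By Lemmas \ref{lem-sat} and \ref{lem-tower}, $H^0(L)\otimes\OO\cong J^1L$. So $|L|$ defines an \'etale map $\cK_{\bar\kappa}\to\PP^{r-1}$, which is an isomorphism. Every component of a fibre over $X^\circ$ then has $L^{r-1}=1$ and $h^0(L)\ge r$. It is therefore $(\PP^{r-1},\OO(1))$, by the classification of polarized varieties of $\Delta$-genus zero \cite{Fuj}. This also holds for $r=1$, which we now allow.

Over such a component, $\cU$ is the blowup of $\PP^r$ at a point $o$, and $\zeta$ is the hyperplane class. The map $\mu$ factors through $\iota\colon\PP^r\to X$. By \eqref{eq-jet}, $\cR^\vee$ is trivial. We obtain
\[
\OO^{r+1}\to\iota^*T_X(-1),
\]
which is the evaluation of all sections on each line through $o$. It has constant rank $\rho$, and $\rho\le r$ because $T_X$ has a summand of degree at least two on each line.

A bundle which is trivial on all lines through $o$ is trivial, by base change on the blowup. Hence the kernel of our map is $\OO(-1)^{r+1-\rho}$. Its image has nonzero $r$-th Chern class, so $\rho=r$. The Euler sequence now gives
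\[
0\to T_{\PP^r}\to\iota^*T_X\to\OO^{n-r}\to0 .
\]
The differential $d\iota$ is nonzero and lands in the first term. As $T_{\PP^r}$ is simple, $\iota$ is a leaf.
\end{proof}

\section{An equivariant fibration by projective spaces}\label{sec-fib}

\begin{theorem}\label{thm-fib}
After iteration, there are an open set $X^\circ\subseteq\cP\subseteq X$ and a smooth $\PP^r$-bundle $\cP\to W$ such that $f$ maps a general fibre onto a fibre by forms of degree $q$. Every totally periodic prime divisor disjoint from $\cP$ is attracting.
\end{theorem}

From now on, leaves have dimension $r$ and their lines are minimal curves. For a leaf $\iota$, an $r$-dimensional component of $\PP^r\times_X\PP^r$ is \'etale over both factors, so it is the graph of an automorphism. It meets the diagonal, which is open, so it is the diagonal. Thus a leaf is the normalization of its image.

Since $H^1(\iota^*T_X)=0$, the leaves have a smooth moduli space $W$, quasi-finite over the Chow variety. The universal family $\cP\to X$ is \'etale, because the normal bundles are trivial. By Theorem \ref{thm-leaf}, its fibres over $X^\circ$ have constant cardinality $N$, so it is finite there. Let $X'\supseteq\cP$ be the normalization of $X$ in $\cP$; it may be disconnected.

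\begin{lemma}\label{lem-web}
After iteration, the preimage of a general leaf is a union of leaves, each mapping to it by forms of degree $q$. Moreover, $X'$ is the normalization of $X'\times_{X,f}X$.
\end{lemma}

\begin{proof}
The operator $qf_*^{-1}$ and its inverse preserve the effective curve classes killed by $H-H_q$, and their $H$-degrees. So they generate a bounded group on the span of these classes, and some positive power is close to the identity. After iteration, every minimal curve $C$ thus satisfies
\begin{equation}\label{eq-rec}
\bigl|-K_X\cdot qf_*^{-1}C-(r+1)\bigr|<1/d .
\end{equation}

Let $y$ be very general, and let $P$ be a leaf through $f(y)$, with line $C$. Let $P'$ be the component of $P\times_{X,f}X$ through $y$. It lies in a fibre of $\cP\times_{X,f}X\to W$, whose total space is \'etale over $X$. Curves in $P'$ have classes proportional to $f_*^{-1}C$, so they are $K_X$-negative. By \cite[II.5.8]{Kol}, applied with a nef divisor pulled back from a compactification of the base, $P'$ contains a rational curve through $y$.

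Take such a curve $C''$ of least degree. Its deformations fixing $y$ stay in $P'$, so bend-and-break gives $-K_X\cdot C''\le r+1$. By \eqref{eq-rec}, $H\cdot C''<d+1$. As $C''$ is a free $q$-curve, it has degree $d$ and class $qf_*^{-1}C$. By \eqref{eq-rec} again, it is minimal. Hence $C''$ is a line of a leaf, and its deformations show that this leaf has the same image as $P'$.

For large $l$, the $l$-jets of the $N$ leaves through the generic point are distinct. They identify the generic fibre of $X'\to X$ with an \'etale subscheme of a Grassmannian of jets. We have shown that this subscheme equals its pullback by $f$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-fib}]
Let $D$ be a totally periodic prime divisor, say $f^{m*}D=\lambda D$. Then $\lambda\deg(f^m|_D)=\deg f^m$ is prime to $p$, so $f^m$ is tamely ramified along $D$. If $\lambda=1$, then the very general points of $D$ are regular, and $D$ meets $X^\circ$. This gives the last assertion of the theorem.

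It remains to show that $X'\to X$ is \'etale over the generic point of every prime divisor $D$. Indeed, $X'$ is then a disjoint union of copies of $X$ by (S). After iteration the lift of $f$ preserves each copy, and we replace $\cP$ and $W$ by one component.

\smallskip\noindent
\textbf{Case 1: a component $D'$ of some $f^{-m}(D)$ meets $X^\circ$.}
Let $y\in D'$ be general. The $N$ points of $\cP$ over $y$ map onto the points of $X'$ over $f^m(y)$. It suffices to show that their images are distinct.

Suppose that $y_1\ne y_2$ have the same image $x'$. Then $X'\to X$ is not \'etale at $x'$. General leaves map into $\cP$, so the divisor over $D'$ through $y_1$ does not dominate $W$. It is therefore a union of leaves.

The rational map from $X'$ to the Chow variety which gives the leaves is defined at $x'$. Hence the leaves $P_1$ and $P_2$ through $y_1$ and $y_2$ satisfy $f^m(P_1)=f^m(P_2)$. Move $y_1$ in the fixed leaf $P_1$. Then $P_2$ stays in the $r$-dimensional set $f^{-m}f^m(P_1)$, so it has finitely many possibilities. It follows that $P_2=P_1$. As $y_1$ is a general point of this leaf, $y_1=y_2$, a contradiction.

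\smallskip\noindent
\textbf{Case 2: all preimages of $D$ lie outside $X^\circ$.}
Then $D$ is totally periodic, with $f^{m*}D=\lambda D$ and $\lambda>1$. Near the generic point of $D$, the map $f^m$ is log \'etale for $(X,D)$. So it identifies the bundle of logarithmic $l$-jets with its pullback.

The leaves give $N$ distinct geometric points of the generic fibre of a Grassmannian of this bundle. Extend $\operatorname{ord}_D$ to an algebraic closure of $k(X)$, and let $c<\infty$ be the largest order of congruence between two of these points. This number does not depend on the extension. Lemma \ref{lem-web} gives $c=\lambda c$, so $c=0$. The $N$ points thus have distinct reductions, and inertia fixes each of them.
\end{proof}

\section{Good reduction along vertical divisors}\label{sec-val}

\begin{notation}\label{not-val}
Put $E=k(X)$ and $K=k(W)$. The generic fibre $P$ of $\cP\to W$ is a Severi--Brauer variety over $K$. Let $R=\bar K[x_0,\dots,x_r]$ be the homogeneous coordinate ring of $P_{\bar K}$, and put $\bar E=E\otimes_K\bar K$.

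Extend $f^*|_K$ to an automorphism of $\bar K$. Then $f$ gives a semilinear map $\varphi\colon R\to R$, which multiplies degrees by $q$. Put $R^\sharp=\varphi(R)$. The extension $R^\sharp\subseteq R$ is finite of degree $q^{r+1}$. This degree is prime to $p$, since $q^r$ divides $\deg f$.

A prime divisor of $X$ is \emph{vertical} if its valuation is nontrivial on $K$. Fix a finite set $\Sigma$ of attracting valuations, and iterate $f$ so that it fixes each up to scaling. Let $\cV$ consist of the positive rational multiples of the vertical divisors and of the members of $\Sigma$. Let $\bar\cV$ be the set of their extensions to $\bar E$. Both sets are stable under images and preimages.

Elements $g_i$ are \emph{orthogonal} for $v$ over a subfield if $v(\sum c_ig_i)=\min v(c_ig_i)$ for all $c_i$ in that subfield; by default the subfield is $\bar K$. We extend $v\in\bar\cV$ to $\cL=\Frac R=\bar E(x_0)$ by making the powers of $x_0$ orthogonal over $\bar E$. The choice of $v(x_0)\in\mathbb Q$ is immaterial. A bar over an element denotes its initial form in the associated graded ring $\gr\cL$.

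We call $v$ \emph{monomial} on $R$ if the monomials in some basis of $R_1$ are orthogonal. Any orthogonal basis of $R_1$ then has this property. The pair $R^\sharp\subseteq R$ has \emph{good reduction} at $v$ if $v$ is monomial on both polynomial rings and $\gr R$ is finite over $\gr R^\sharp$.
\end{notation}

\begin{theorem}\label{thm-good}
The pair $R^\sharp\subseteq R$ has good reduction at every $v\in\bar\cV$.
\end{theorem}

We first extend $v$ to differential forms. Since $v|_E$ is divisorial, $v$ is an Abhyankar valuation over $\bar K$. Thus $\mathbb F=\Frac\gr\cL$ is finitely generated of transcendence degree $r+1$ over the perfect field $\Frac\gr\bar K$.

Choose $z_0=x_0$ and $z_1,\dots,z_r\in\bar E$ whose initial forms are a $p$-basis of $\mathbb F$. The monomials $z^\alpha$ with $0\le\alpha_i<p$ are an orthogonal basis of $\cL$ over $\cL^p$. Declare the wedge products of the $d\log z_i$ to be orthogonal over $\cL$ and of value zero. Computing in this basis shows the following.
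\begin{itemize}
\item We have $v(d\omega)\ge v(\omega)$, so the definition is independent of the $z_i$. For $x\in R_1$ we have $v(dx)=v(x)$.
\item Initial forms of differential forms are differential forms of $\mathbb F$, compatibly with $d$, with wedge products and with the Cartier operator $\mathsf C$.
\item Suppose that $v$ is the only extension of its restriction to $\varphi(\cL)$. By Ostrowski's lemma, the graded extension has degree prime to $p$, so a $p$-basis remains a $p$-basis. Hence pullback from $\varphi(\cL)$ preserves the values of forms, and the trace does not decrease them.
\end{itemize}

Let $\delta(v)$ be the infimum of the numbers $c\ge0$ with the following property: every homogeneous exact form $\omega\in d\Omega^\bullet_R$ equals $d\beta$ for a homogeneous $\beta\in\Omega^\bullet_R$ with $v(\beta)\ge v(\omega)-c$. Here $dx_i$ has degree one.

There is a graded $R^p$-linear operator $s$ on $\Omega^\bullet_R$ with $dsd=d$, defined over $\mathbb F_p$ and preserving multidegrees. It extends to an $\cL^p$-linear operator on a space with a finite orthogonal basis, so it is bounded. Thus $\delta(v)<\infty$, and $\delta(v)=0$ if $v$ is monomial. The converse is the main point.

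\begin{lemma}\label{lem-cartier}
If $\delta(v)=0$, then $v$ is monomial.
\end{lemma}

\begin{proof}
Let $\omega\in\Omega^j_R$ have degree $l$, and suppose that $d\bar\omega=0$. Then $v(d\omega)>v(\omega)$. As $\delta(v)=0$, we can subtract a form of larger value to make $\omega$ closed. Consequently:
\begin{equation}\label{eq-C}
\mathsf C(\bar\omega)\text{ is zero or the initial form of an element of }\Omega^j_R\text{ of degree }l/p .
\end{equation}

Suppose that $y_1,\dots,y_j\in R_1$ satisfy $\eta=d\bar y_1\wedge\dots\wedge d\bar y_j\ne0$. Let $\mathcal H$ be the set of $h\in\mathbb F$ such that $h\eta$ is the initial form of a $j$-form with constant coefficients. We claim that $\mathcal H\subseteq\gr\bar K$.

Let $h\in\mathcal H$. Constant forms are closed, so $dh\wedge\eta=0$. Hence $h=\sum h_\alpha^p\,\bar y^\alpha$ with $0\le\alpha_i<p$. The form $h\eta\prod\bar y_i^{\,p-1-\alpha_i}$ is closed of degree $pj-|\alpha|$, and $\mathsf C$ sends it to $h_\alpha\eta$. But $\Omega^j_R$ is zero in degrees less than $j$. By \eqref{eq-C}, $h_\alpha=0$ for $\alpha\ne0$, and $h=h_0^p$ with $h_0\in\mathcal H$. So $h$ has $p^e$-th roots for all $e$. It is therefore algebraic over $\Frac\gr\bar K$, and being homogeneous it lies in $\gr\bar K$. This proves the claim.

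Suppose that $j\le r$, and take $y\in R_1$ outside the span of the $y_i$. Write $dy=\sum c_i\,dy_i+\omega$, with $c_i\in\cL$ and $\omega$ in an orthogonal complement of the $dy_i$. A subextension of an Abhyankar extension is Abhyankar. So either $c_i\in\bar K$, or some $c_i-a_i$ with $a_i\in\bar K$ has initial form outside $\gr\bar K$. Subtracting a combination of the $y_i$ from $y$, we may assume that each $c_i$ is zero or has $\bar c_i\notin\gr\bar K$.

If $d\bar y\wedge\eta=0$, then $d\bar y=\sum_{i\in I}\bar c_i\,d\bar y_i$ for a nonempty set $I$. Wedging with all but one of the $d\bar y_i$ gives $\bar c_i\in\mathcal H$ for $i\in I$, contrary to the claim. So we can take $y_{j+1}=y$.

By induction we obtain a basis of $R_1$ whose initial forms have independent differentials. These initial forms are algebraically independent over $\gr\bar K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-good}]
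Consider the restrictions $w$ to $K$ of the members of $\cV$. Each is trivial or divisorial. Over a given extension of $w$ to $\bar K$ there are finitely many members of $\bar\cV$, up to scaling. Their number $N(w)$ depends only on $w$. The map $v\mapsto v\circ\varphi$ is a surjection between these finite sets, so $N(w)\ge N(w\circ f^*)$.

Call $w$ \emph{ordinary} if the only member of $\cV$ over it is a vertical divisor meeting $\cP$. Then $N(w)=1$ and the corresponding valuations are monomial, since $\cP\to W$ is \'etale locally trivial. Up to scaling, all but finitely many $w$ are ordinary. So there are two cases.
\begin{enumerate}
\item[(i)] Some iterated preimage of $w$ is ordinary. Then $N(w)=1$.
\item[(ii)] The valuation $w$ is totally periodic and not ordinary. Then $N$ is constant on its orbit, and the members of $\cV$ over $w$ are totally periodic.
\end{enumerate}
In case (ii), all these members are attracting. If $w$ is trivial, they come from $\Sigma$. Otherwise they share their multiplier $\lambda$ with $w$, and one of them comes from $\Sigma$ or is disjoint from $\cP$, so Theorem \ref{thm-fib} applies.

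In both cases the surjections above are bijections. Thus every $v\in\bar\cV$ is the only extension of its restriction to $\varphi(\bar E)$, and hence also of its restriction to $\varphi(\cL)$. Pulling back an exact form, choosing a primitive and taking its normalized trace, we find
\[
\delta(v\circ\varphi)\le\delta(v).
\]
The number $\delta(v)$ depends only on $v|_E$ and scales with $v$. In case (i), the inequality gives $\delta(v)=0$ directly. In case (ii), it gives $\lambda\delta(v)\le\delta(v)$ with $\lambda>1$, so again $\delta(v)=0$.

By Lemma \ref{lem-cartier}, both $v$ and $v\circ\varphi$ are monomial. Since the extension is unique, characteristic polynomials show that $\gr R$ is integral over $\gr R^\sharp$.
\end{proof}

\section{Splitting the fibration}\label{sec-split}

We keep Notation \ref{not-val} and iterate $f$ so that $q>n+1$. We shall repeatedly use that an element of $K$ is constant if it has nonnegative value on all vertical divisors.

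\begin{theorem}\label{thm-split}
We have $P\cong\PP^r_K$. After iteration, it has affine coordinates $t_1,\dots,t_r$ with the following properties.
\begin{enumerate}
\item The monomials in the $t_i$ are orthogonal over $K$ for every $v\in\cV$.
\item Scaling the $t_i$ defines a regular action of $\Gm^r$ on $X$.
\item There is an endomorphism $f'$ of $X$ with $f'^*|_K=f^*|_K$ and $f'^*t_i\in K^*t_i^q$, which acts as $f$ does on $\cV$ and on $\Pic X$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop-split}
Let $F\colon Q\to Q^\sharp$ be a finite morphism of $s$-dimensional Severi--Brauer varieties over $K$, given by forms of degree $q$, with $K(Q)\subseteq E$. Let $S^\sharp\subseteq S$ be their homogeneous coordinate rings over $\bar K$. Suppose that this pair has good reduction at every $v\in\bar\cV$.

Then $Q$ and $Q^\sharp$ are split. There are $K$-rational bases $x_i$ of $S_1$ and $F_i$ of $S^\sharp_q$ which, for every $v\in\bar\cV$, are orthogonal and satisfy $v(F_i)=q\,v(x_i)$.
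\end{proposition}

Call a nonzero proper subspace $U\subset S_1$ \emph{descending} if $U^\sharp=S^\sharp_q\cap\operatorname{Sym}^qU$ has the same dimension as $U$. This means that $F$ descends along the corresponding linear projection.

\begin{lemma}\label{lem-desc}
Every descending subspace defines a linear subvariety of $Q$ over $K$.
\end{lemma}

\begin{proof}
We first show that the scheme of pairs $(U,U^\sharp)$ is unramified. Choose bases $x_0,\dots,x_c$ of $U$ and $F_0,\dots,F_c$ of $U^\sharp$, and choose complements of both. A tangent vector consists of elements $y_j$ and $G_i$ of the complements with
\[
G_i-\sum_{j\le c}y_j\,\partial F_i/\partial x_j\in\operatorname{Sym}^qU .
\]
Setting $x_0=\dots=x_c=0$ gives $G_i=0$, as $F$ is finite. The sum then vanishes. The Jacobian of $F_0,\dots,F_c$ is nonzero since $p\nmid q$, so all $y_j=0$.

This scheme is therefore finite \'etale over $K$. Its base change to $E$ is unramified along the nonvertical divisors. Let $v\in\bar\cV$ lie over a vertical divisor. The same computation for the reduction of $F$ shows that distinct pairs have distinct reductions. Inertia at $v$ acts trivially on the residue field of $v$, hence on the reduction of $Q$. So it fixes every pair. By purity and (S), the scheme splits over $E$, and hence over $K$.
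\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-split}]
We use induction on $s$, the case $s=0$ being clear.

\smallskip\noindent
\textbf{Case 1: there is a descending subspace $U$.}
The ring $S''=\bar K[U,S^\sharp_q]$ is a polynomial ring, and $S$ is finite over it of degree a power of $q$. The normalized trace $S\to S''$ gives a retraction $S_1\to S''_1=U$. By good reduction, each $v$ is the only extension of its restriction to $\Frac S^\sharp$, so the retraction does not decrease $v$. Its kernel $U'$ is thus a complement of $U$ which is orthogonal for all $v$ at once.

Likewise, set $U'$ equal to zero and then take the normalized trace from $\operatorname{Sym}U$ to $\bar K[U^\sharp]$. This gives a retraction $S^\sharp_q\to U^\sharp$ which decreases no $v$, and hence an orthogonal complement of $U^\sharp$. By Lemma \ref{lem-desc}, both complements define linear subvarieties over $K$.

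The pairs $\bar K[U^\sharp]\subseteq\operatorname{Sym}U$ and $S^\sharp/(U^\sharp)\subseteq S/(U)\cong\operatorname{Sym}U'$ have good reduction at every $v$, as one sees in adapted orthogonal bases. Apply induction to both and combine the resulting bases.

\smallskip\noindent
\textbf{Case 2: there is no descending subspace.}
Let $\mathcal M$ be the affine variety of self-maps of $\PP^s$ given by forms of degree $q$. The group $\mathbf G=\PGL_{s+1}\times\PGL_{s+1}$ acts on it through source and target.

Suppose that $F$ has a limit in $\mathcal M$ under a nontrivial one-parameter subgroup. The limit is finite and equivariant, so the weights on the target are $q$ times those on the source, up to a shift. The linear forms of largest weight then span a descending subspace, a contradiction. By the Hilbert--Mumford criterion \cite{GIT}, $F$ is stable, with finite stabilizer. The same argument shows that a valuation $v\in\bar\cV$ which is trivial on $K$ is constant on $S_1\setminus\{0\}$.

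Every $\mathbf G$-invariant function on $\mathcal M$ takes at $F$ a value in $K$. By good reduction, this value is integral on all vertical divisors, so it is constant. Hence $F$ is geometrically equivalent to some $F^0\in\mathcal M(k)$. Let $G$ be the finite stabilizer scheme of $F^0$. The equivalences between $F^0$ and $F$ form a $G$-torsor $\cT$ over $K$.

The orbit map of $F^0$ is finite. So an equivalence between two integral points of the orbit is integral. Consequently, in coordinates with $F=F^0$, the $x_i$ are orthogonal and of equal value for every $v$. It remains to prove that $\cT$ is trivial, for then we may take $F_i=F^0_i(x)$.

We claim that $G$ acts generically freely on the source. Let $\mathcal N$ be the kernel of $\operatorname{Lie}G\otimes\OO\to T_{\PP^s}$. Since $F^0$ is separable, $\mathcal N$ is the pullback of the analogous kernel on the target. So $q$ divides $\deg\mathcal N$. Also $-(s+1)\le\deg\mathcal N\le0$, as $T_{\PP^s}$ is globally generated. Thus $\mathcal N$ has degree zero and is a constant subspace. The action on the source is faithful, so $\mathcal N=0$, and the claim follows.

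Choose a dense invariant open set $O\subseteq\PP^s$ such that $O\to O/G$ is a torsor. Since $Q=(\PP^s\times\cT)/G$, we get a rational map $X\dashrightarrow O/G$ which pulls this torsor back to $\cT_E$. The map is defined at the generic point of every vertical divisor, because the ratios $x_i/x_0$ have algebraically independent residues there. The local rings of the other divisors contain $K$. So $\cT_E$ is trivial by Lemma \ref{lem-S}. As $K$ is algebraically closed in $E$, the torsor $\cT$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-split}]
Apply Proposition \ref{prop-split} to $R^\sharp\subseteq R$, using Theorem \ref{thm-good}. The coordinates $t_i=x_i/x_0$ satisfy (1).

Let $D_i$ be the closure of $\{x_i=0\}$. Then $D_0$ and the vertical divisors generate $\Pic X$. By (1), the sections of a very ample divisor supported on these divisors form a multigraded subspace of $K[t_1,\dots,t_r]$. This gives (2).

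For (3), take $\varphi$ defined over $K$, and write $\varphi(x_i)=\sum a_{ij}F_j$. Both bases are orthogonal for every $v$, so
\[
v(a_{ij}F_j)\ge v(\varphi(x_i)),\qquad v(\det(a_{ij}))+\sum v(F_j)=\sum v(\varphi(x_i)).
\]
Choose a permutation $\varpi$ with all $c_i:=a_{i\varpi(i)}$ nonzero. Then $\prod c_i/\det(a_{ij})$ has nonnegative values, so it is constant. Therefore
\begin{equation}\label{eq-mono}
v(\varphi(x_i))=v\bigl(c_ix_{\varpi(i)}^q\bigr)\qquad\text{for all }v\in\cV .
\end{equation}

Define a rational self-map $f'$ by $f^*$ on $K$ and by $x_i\mapsto c_ix_{\varpi(i)}^q$. By (1) and \eqref{eq-mono}, each member of $\cV$ has the same image and the same preimages under $f'$ as under $f$. The map $f'$ is also finite on the generic fibre. Hence the normalization $\tilde X$ of $X$ along $f'^*\colon E\to E$ has the same prime divisors as $X$.

By \eqref{eq-mono}, we have $f^*D_0\sim qD_{\varpi(0)}=f'^*D_0$. So $f'^*=f^*$ on divisor classes. The class $f'^*H$ is then ample on both $\tilde X$ and $X$, which gives $\tilde X\cong X$. Thus $f'$ is a finite morphism. Finally, iterate to make $\varpi$ trivial.
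\end{proof}

\section{The structure theorem}\label{sec-str}

Let $T$ be a toric variety. We call a valuation of $T\times Y$ \emph{toric} if it is trivial on $k(Y)$ and the characters of the torus are orthogonal over $k(Y)$.

\begin{theorem}\label{thm-str}
Assume {\rm(S)} and {\rm(E)}, and let $\Sigma$ be a finite set of attracting valuations. Then $X\cong T\times Y$ with $T$ toric, in such a way that all members of $\Sigma$ are toric and an iterate of $f$ is $f_T\times f_Y$, with $f_Y$ an automorphism.
\end{theorem}

\begin{proof}
We use induction on $n$. If $\deg f=1$, then $\Sigma$ is empty and we take $Y=X$. Otherwise apply Theorems \ref{thm-fib} and \ref{thm-split}.

\smallskip\noindent
\textbf{Step 1: a smooth model of the base.}
Let $\Gm$ act by scaling all the $t_i$ simultaneously. Let $Z$ be the component of the fixed locus which contains the limits at $0$ of general points. It is the closure of the section $\{t=0\}$. By \cite{BB}, $Z$ is smooth, and the points with limit in $Z$ form an open set $X^+$ which is an $\mathbb A^r$-bundle over $Z$. We have $k(Z)=K$. Since $X$ is birational to $Z\times\PP^r$, the variety $Z$ satisfies (S).

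The finite map $f'$ is equivariant for the $q$-th power map of $\Gm$. So the fixed locus equals its preimage, and its components are permuted. It follows that $f'^{-1}(Z)=Z$ and $f'^{-1}(X^+)=X^+$. The endomorphism $g=f'|_Z$ has degree $\deg f/q^r$, and it satisfies (E) by restriction.

The vertical divisors disjoint from $X^+$ are totally periodic. They are disjoint from $\cP$, since $Z$ meets every fibre of $\cP\to W$. So they are attracting by Theorem \ref{thm-fib}. Let $\Sigma_Z$ consist of the nontrivial restrictions to $K$ of these divisors and of the members of $\Sigma$. It is a finite set of attracting valuations for $g$. By induction, $Z\cong T'\times Y'$, the members of $\Sigma_Z$ are toric, and after iteration $g=g_{T'}\times g_{Y'}$ with $g_{Y'}$ an automorphism.

\smallskip\noindent
\textbf{Step 2: the prime divisors of $X$.}
Over each prime divisor $w$ of $Z$ lies a unique prime divisor $v_w$ of $X^+$. Put $N_i=\sum_wv_w(t_i)\,w$. From $f'^*t_i\in K^*t_i^q$ we get $g^*N_i\sim qN_i$.

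The integer $q>1$ is not an eigenvalue of an automorphism of a lattice. So the component of $N_i$ in $\Pic Y'$ is numerically trivial, and it is trivial by Lemma \ref{lem-S}. After multiplying $t_i$ by an element of $K^*$, we may assume that $N_i$ is supported on the toric boundary.

The $t_i$ and the characters of $T'$ identify $E$ with the function field of $\Gm^b\times Y'$, where $b=r+\dim T'$. By Theorem \ref{thm-split}(1), a member of $\cV$ is toric whenever its restriction to $K$ is toric or trivial. In particular, the members of $\Sigma$ are toric. Moreover, the prime divisors of $X$ are exactly those of $\Gm^b\times Y'$ together with finitely many toric valuations. The latter are the $D_i$, the $v_w$ over the toric boundary, and the vertical divisors disjoint from $X^+$.

\smallskip\noindent
\textbf{Step 3: the product decomposition.}
A very ample divisor on $X$ is linearly equivalent to the closure of $\Gm^b\times D$, for a divisor $D$ on $Y'$, plus a combination of these toric divisors. Its space of sections is the tensor product of $H^0(Y',D)$ with the span of finitely many characters. So it embeds $X$ as a Segre product $T\times Y$. Both factors are smooth, $T$ is toric, and $k(Y)=k(Y')$.

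The map $f^*$ restricts to an automorphism of $k(Y)$. Hence $f$ descends to a birational endomorphism $f_Y$ of $Y$, which is finite and so an automorphism.

The pullback of an ample class on $T$ by $\mathrm{pr}_T\circ f$ has the form $D_T+D_Y$, with $D_T$ ample on $T$ and $D_Y$ nef on $Y$. Its $(b+1)$-st power is zero, so $D_Y\equiv0$. Thus $\mathrm{pr}_T\circ f$ factors through $T$.
\end{proof}

\section{Proofs of the main results}

We return to an arbitrary algebraically closed field $k$. The decompositions in question descend from any algebraically closed extension, by spreading out and specializing. So we may assume that $k$ is uncountable. On a projective toric variety, the $\ell$-th power map is polarized of invertible degree for every prime $\ell\ne p$. This gives all the existence statements.

\begin{proof}[Proof of the Main Theorem]
Let $f$ be a non-isomorphic endomorphism of invertible degree. If $p>0$, then (E) holds after iteration, and Theorem \ref{thm-str} applies. We have $\dim T>0$ since $\deg f>1$.

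Let $p=0$. Spread out $(X,f)$ over a finitely generated ring. Choose a geometric closed fibre $X_0$ which is smooth and Fano, has $H^0(\Omega^1)=H^1(\OO)=0$, and has characteristic not dividing $\deg f$. It is simply connected by specialization. So $X_0\cong T_0\times Y_0$ as above.

By Bott vanishing, $H^1(T_0,T_{T_0})=0$. The K\"unneth formula then shows that $H^i(T_{Y_0})\to H^i(T_{X_0})$ is bijective for $i=1$ and injective for $i=2$. So every formal deformation of $X_0$ is the product of the toric lift of $T_0$ with a deformation of $Y_0$. Algebraizing with the anticanonical bundle gives $X\cong T\times Y$.

An iterate of $f$ fixes the extremal rays of the nef cone, so it has the form $f_T\times f_Y$. The degree of $f_Y$ is computed by intersection numbers, so it is one, as on the closed fibre.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-fano}]
Only (3)$\Rightarrow$(1) remains. Condition (S) holds by Lemma \ref{lem-fanoS} if $p>0$, and by rational connectedness if $p=0$. In the decomposition of the Main Theorem, $f_Y$ is an int-amplified automorphism. So $Y$ is a point.
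\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-pol}]
If $p>0$, apply Theorem \ref{thm-str}; again $Y$ is a point.

If $p=0$, spread out $X$, $f$ and an ample $H$ with $f^*H\sim qH$. Over a dense open subset of the base, the geometric closed fibres satisfy the hypotheses, so they are toric. There are only finitely many polarized toric varieties of given dimension and degree \cite{LZ}. For one of them, the scheme of polarized isomorphisms with our family dominates the base. Hence $X$ is toric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In (1), the endomorphism is int-amplified, so $X$ is toric by Theorem \ref{thm-fano}. A smooth projective toric variety of Picard number one is a projective space.

In (2), the Main Theorem applies by Lemma \ref{lem-fanoS}. The Fano factor $Y$ is a point, $\PP^1$ or a del Pezzo surface.
\end{proof}

\begin{example}\label{ex}
We show that the Main Theorem fails without (S). Waldron and Witaszek \cite{WW} constructed an irregular smooth Fano fourfold in characteristic two. In that characteristic, let $Y$ be a smooth Fano variety of least dimension with $H^1(Y,\OO_Y)\ne0$.

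Choose a nonzero class $\eta\in H^1(Y,\OO_Y)$ with $\Fr^*\eta=c\eta$, where $c\in\{0,1\}$. It defines a nonsplit extension $\mathcal E$ of $\OO_Y$ by $\OO_Y$. Since $\mathcal E$ is nef with trivial determinant, $X=\PP(\mathcal E)$ is Fano. The structure group of $X\to Y$ reduces to $G=\{z^p=cz\}\subset\mathbb G_a$. The map
\[
z\longmapsto z+\frac1{z^p-cz}
\]
commutes with $G$, so it defines an endomorphism of $X$ of degree $p+1$.

Suppose that $X\cong T\times Y'$ with $T$ toric of positive dimension. Since $\Pic X=\Pic T\oplus\Pic Y'$, the ruling is a product of contractions $T\to T_1$ and $Y'\to Y_1$. We have $H^1(T_1,\OO)=0$, so $T_1$ is a point by the minimality of $Y$. Hence $T=\PP^1$ and the ruling is trivial, that is, $\mathcal E\cong N^{\oplus2}$ for a line bundle $N$. This $N$ is numerically trivial and has a section, so it is trivial. Then the extension splits, a contradiction.
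\end{example}

\end{document}
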